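\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\e}{{\rm e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\bM}{{\mathbf M}}
\newcommand{\bN}{{\mathbf N}}
\newcommand{\bc}{{\mathbf c}}
\newcommand{\tG}{\widetilde G}
\newcommand{\tGa}{\widetilde\Gamma}
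\newcommand{\smat}[1]{\left(\begin{smallmatrix}#1\end{smallmatrix}\right)}
\newcommand{\jac}[2]{\left(\tfrac{#1}{#2}\right)}
\newcommand{\md}[1]{\ ({\rm mod}\ #1)}

\title[Quantum modular forms at primes]{Quantum modular forms at prime values\\ of binary quadratic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an arbitrary unitary multiplier system for $SL(2,\Z)$, of any real weight and dimension, oscillates along the vectors at which an irreducible binary quadratic form takes a prime value, unless a congruence prevents it. The form may be definite or indefinite.

It follows that these vectors are distributed in the expected proportions among the orbits of any noncongruence subgroup of finite index, that modular symbols at their slopes are equidistributed in residue classes, and that the non-zero real multiples of their Dedekind sums are equidistributed modulo~$1$. By a separate argument we determine the set of all values of the Dedekind sum, which proves a conjecture of Girstmair.
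\end{abstract}

\subjclass[2020]{11N32 (Primary); 11F06, 11F20, 11F67, 11N36 (Secondary)}
\keywords{Multiplier systems, noncongruence subgroups, modular symbols, Dedekind sums, primes}

\maketitle

\section{Quantum modular forms and primes}

Put $\Gamma=SL(2,\Z)$. In Zagier's terminology~\cite{Zagier}, a quantum modular form of weight~$0$ is a function $f$ on $\mathbb P^1(\Q)$ for which the differences $f(\gamma x)-f(x)$ are better behaved than $f$ itself. Modular symbols and Dedekind sums are the basic examples. Bettin and Drappeau~\cite{BD} found the limit laws of a large class of such functions on fractions of bounded denominator, by estimating the mean of $\e(tf)=\exp(2\pi i tf)$ for $t$ close to~$0$. For modular symbols and Dedekind sums the limit laws have now been obtained with a single denominator~\cite{KL,Cauchy}.

The distribution of $f$ modulo~$1$, or in residue classes, depends instead on the mean of $\e(tf)$ for fixed $t$. It is understood on average over all fractions~\cite{Vardi,Myerson,LS,CN}. In this paper we keep only the fractions $x/y$ for which $x^2+y^2$, or another binary quadratic form, is a prime.

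In the two examples above, $\e(tf)$ is a coefficient of a multiplier system. We know of two kinds of multiplier systems for which such sums over primes have been estimated.
\begin{itemize}
\item The trivial one leads to sums of $\e(\kappa\bar x/y)$ with $\kappa\in\Z$. Cancellation there amounts to the equidistribution of roots of quadratic congruences to prime moduli, due to Duke, Friedlander and Iwaniec~\cite{DFI} for definite forms and to T\'oth~\cite{Toth} for indefinite ones.
\item The theta multiplier leads to the Jacobi symbol $\jac xy$. Friedlander and Iwaniec~\cite{FI} proved, with a power saving, that it is equidistributed over the primes $x^2+y^2$.
\end{itemize}
These functions are given by explicit formulae, and one knows what happens to them when $x+iy$ is multiplied by a Gaussian integer. No such rule is available for a noncongruence subgroup. We show that none is needed.

Let $\tG$ be the universal cover of $SL(2,\R)$ and $\tGa$ the preimage of $\Gamma$. Each $g\in\tG$ is uniquely written as $k(\theta)a(r)n(\tau)$ with $\theta,\tau\in\R$ and $r>0$, where the three one-parameter groups lie above
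$$\smat{\cos\theta&-\sin\theta\\ \sin\theta&\cos\theta},\qquad \smat{r&0\\0&1/r},\qquad \smat{1&\tau\\0&1}.$$
For a primitive vector $z\in\Z^2$, let $\gamma_z$ be the element of $\tGa$ with first column $z$, $\theta\in(-\pi,\pi]$ and $\tau=\tau_z\in[0,1)$. By a \emph{multiplier system} we mean a unitary representation $\rho$ of $\tGa$ on a finite-dimensional space $\cV$. It is \emph{congruence} if it factors through some $SL(2,\Z/c\Z)$. Given a unit vector $\xi\in\cV$ and $\kappa\in\R$ with $\rho(n(1))\xi=\e(\kappa)\xi$, put
\begin{equation}\label{eq:h}
h(z)=\e(-\kappa\tau_z)\rho(\gamma_z)\xi,
\end{equation}
and $h(z)=0$ if $z$ is not primitive.

Throughout, $Q$ is a primitive integral binary quadratic form, irreducible over $\Q$. For a convex set $\cK\subset[-1,1]^2$ we write
$$\Omega_R=\{z\in\Z^2\cap R\cK:\ |Q(z)|\text{ is prime}\}.$$

\begin{theorem}\label{th:main}
Let $\rho$ be an irreducible multiplier system. If $\rho$ is congruence, assume that $\kappa\ne0$. Then, uniformly in $\cK$,
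\begin{equation}\label{eq:main}
\sum_{z\in\Omega_R}h(z)=o\Big(\frac{R^2}{\log R}\Big)\qquad(R\to\infty).
\end{equation}
\end{theorem}

The exception is necessary, since $h$ is periodic when $\rho$ is congruence and $\kappa=0$.

The theorem has two limitations. As in~\cite{DFI}, the sieve gives no power saving. Moreover, $\Omega_R$ involves many denominators. We therefore fall short of the main open problem of this kind, the conjecture of Mazur and Rubin that modular symbols with one large denominator are equidistributed in residue classes. For denominators which are large powers of a fixed prime, He and Yan~\cite{HY} prove that every admissible class is attained.

\section{Applications}

Fix $\cK$ with non-empty interior. By Hecke's theory~\cite{Hecke} we have $|\Omega_R|\asymp R^2/\log R$. We denote by $\E_R$ the mean over $z=(x,y)\in\Omega_R$.

\subsection{Noncongruence subgroups}

Bourgain, Gamburd and Sarnak~\cite{BGS} proposed that the prime values of a polynomial on an orbit of a Zariski dense subgroup of $\Gamma$ are governed by congruences alone. Their sieve produces almost primes; see also~\cite{BK} for the form $x^2+y^2$. For subgroups of finite index we obtain primes, with an asymptotic formula.

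\begin{corollary}\label{cor:orbit}
Let $\Lambda\subset\Gamma$ have finite index, and let $\overline\Lambda$ be the smallest congruence subgroup containing it. Let $z_0$ be a primitive vector, with stabilizers $\Lambda_0$ and $\overline\Lambda_0$. Then
$$|\Omega_R\cap\Lambda z_0|=\frac{[\overline\Lambda_0:\Lambda_0]}{[\overline\Lambda:\Lambda]}\,|\Omega_R\cap\overline\Lambda z_0|+o(|\Omega_R|).$$
\end{corollary}

The set $\overline\Lambda z_0$ is defined by congruences, so the count on the right is classical. Representations with infinite image give the following statement.

\begin{corollary}\label{cor:compact}
Let $\iota:\tGa\to K$ be a homomorphism with dense image in a compact connected group. Then the pairs $(\tau_z,\iota(\gamma_z))$, $z\in\Omega_R$, become equidistributed in $[0,1)\times K$.
\end{corollary}

\subsection{Modular symbols}

Let $f$ be a cusp form of weight $2$ for $\Gamma_1(N)$, and put $\langle x\rangle={\rm Re}\big(2\pi i\int_x^{i\infty}f(w)\,dw\big)$. The periods $\langle\gamma\infty\rangle$, $\gamma\in\Gamma_1(N)$, form a subgroup $P$ of $\R$.

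\begin{corollary}\label{cor:symbols}
If $tP\not\subset\Z$, then $\E_R\,\e(t\langle x/y\rangle)\to0$. In particular, if $\langle\cdot\rangle$ takes integer values and $P+m\Z=\Z$, then $\langle x/y\rangle$ becomes equidistributed modulo $m$.
\end{corollary}

For the form attached to an elliptic curve over $\Q$, suitably normalized, this applies to all but finitely many primes $m$. The corresponding results over all fractions are due to Lee and Sun~\cite{LS} and to Constantinescu and Nordentoft~\cite{CN}.

\subsection{Dedekind sums}

Let $s(x,y)$ be the Dedekind sum, for $y\geq1$ and $(x,y)=1$. Vardi~\cite{Vardi} proved that $ts(x,y)$ is equidistributed modulo~$1$ for each real $t\neq0$. This persists along primes.

\begin{corollary}\label{cor:dedekind}
Suppose that $\cK$ lies in the half-plane $y>0$. For each real $t\ne0$, the numbers $ts(x,y)$, $(x,y)\in\Omega_R$, become equidistributed modulo~$1$.
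\end{corollary}

One may also ask which numbers are Dedekind sums at all. The only integer of the form $12s(a,b)$ is $0$. The next theorem, whose proof does not use Theorem~\ref{th:main}, describes the other values.

\begin{theorem}\label{th:values}
Let $q\geq2$ and $(k,q)=1$. Then $k/q=12s(a,b)$ for some coprime $a,b\geq1$ if and only if the following conditions hold:
\begin{enumerate}
\item[(i)] $3\mid kq$;
\item[(ii)] if $q$ is odd, then $k\equiv q-1\md4$;
\item[(iii)] if $q$ is an odd square, then $8\mid k$.
\end{enumerate}
\end{theorem}

Girstmair~\cite{Girstmair} found these conditions and conjectured that they are sufficient. Kural~\cite{Kural} proved this for $q$ even, for squares divisible by $3$ or $5$, and for $q\leq200$.

\section{Overview}

\subsection{Reduction to an average over all matrices}

Let $X\asymp R^2$. The sieve of~\cite{DFI} requires linear sums with moduli up to $X^{1/2-\eps}$, and bilinear sums with one variable up to $X^{1/3-\eps}$. The condition $d\mid Q(z)$ places $z$ in a lattice $M\Z^2$ of determinant $d$. After an application of Cauchy's inequality we must therefore estimate sums over $v$ of $h(Mv)$, and of $h(M_1v)\otimes\overline{h(M_2v)}$. These involve Hecke translates of $\rho$ of very large level, for which we do not try to prove a spectral gap.

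We write instead $v=\gamma u$, where $\gamma\in\Gamma$ carries most of the continued fraction of $v$ and $u$ is short. By modularity, the size of the sum over $u$ essentially depends only on the coset $\Gamma M\gamma$. There are about $D$ matrices $M$ with $d\asymp D$, but a divisor bound shows that the cosets $\Gamma M\gamma$ spread over all the $\asymp D^2$ cosets with such a determinant. By positivity we can then sum over \emph{all} integer matrices $N$ in a box. In this larger family $Nu$ and $Nu'$ are independent, apart from a congruence to a small modulus. The role of modularity is comparable to that of carry propagation in the work of Mauduit and Rivat~\cite{MR} on the digits of primes.

\subsection{Statement of the general criterion}

Let $\cV$ be a finite-dimensional Hilbert space. We consider functions $h:\Z^2\to\cV$ with $\|h\|\leq1$, supported on primitive vectors, which satisfy two hypotheses.
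\begin{enumerate}
\item[(H1)] (Modularity) For each $\sigma\in\Gamma$, the set $\R^2\smallsetminus\{0\}$ is a disjoint union of at most four convex cones, on each of which there is a unitary operator $U$ such that
$$h(\sigma z)=Uh(z)+O\Big(\frac{\|\sigma\|}{|z|\,|\sigma z|}\Big).$$
\item[(H2)] (Cancellation in progressions) There is $\delta\in(0,1]$ such that for all integers $c\geq1$, all $z_0\in\Z^2$, $T\geq1$ and convex $\cC\subset[-T,T]^2$,
$$\sum_{z\in\cC,\ z\equiv z_0\md c}h(z)\ll cT^{2-\delta}.$$
\end{enumerate}

\begin{theorem}\label{th:general}
If $h$ satisfies \textup{(H1)} and \textup{(H2)}, then \eqref{eq:main} holds uniformly in $\cK$.
\end{theorem}

We prove this in Sections~\ref{sec:lemmas}--\ref{sec:sieve}. In Section~\ref{sec:mult} we verify the hypotheses for the functions~\eqref{eq:h}, which gives Theorem~\ref{th:main}.

\subsection*{Notations}

Vectors are columns, $|z|$ is the supremum norm, and $\|M\|$ is the operator norm of a matrix. The least prime factor of $n$ is $P^-(n)$, with $P^-(1)=\infty$. Implied constants may depend on $Q$ and $h$. We take $X=C_QR^2$, with $C_Q$ so large that $|Q|<X$ on $[-R,R]^2$.

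\section{Lemmas}\label{sec:lemmas}

\subsection{The lattices attached to $Q$}

\begin{lemma}\label{lem:lattices}
There are a finite set $\cQ$ of irreducible integral forms and, for each $d\geq1$, a set $\cA_d$ of $O(2^{\omega(d)})$ integer matrices of determinant $d$, with the following properties.
\begin{enumerate}
\item A primitive vector $z$ satisfies $d\mid Q(z)$ if and only if $z\in M\Z^2$ for some $M\in\cA_d$, and this $M$ is unique.
\item Each $M\in\cA_d$ has coprime entries, $\|M\|\ll d^{1/2}$ and $\|M^{-1}\|\ll d^{-1/2}$.
\item The form $Q_M(v)=Q(Mv)/d$ belongs to $\cQ$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the lattices $\Z z+d\Z^2$, with $z$ primitive and $d\mid Q(z)$. They have index $d$, so each is determined by any primitive vector it contains. They correspond to the zeros of $Q$ in $\mathbb P^1(\Z/d\Z)$, of which there are $O(2^{\omega(d)})$. On such a lattice $Q$ is divisible by $d$, and vanishes only at $0$. Its non-zero vectors thus have length $\gg d^{1/2}$, and a reduced basis has length $\ll d^{1/2}$. Let $M$ be the matrix of a positively oriented reduced basis. Then $Q_M$ is integral with bounded coefficients, and the remaining claims are clear.
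\end{proof}

We call $\sigma\in\Gamma$ \emph{special} if it preserves one of the forms in $\cQ$. The group of automorphs of such a form is finite, or has a subgroup of finite index generated by a hyperbolic element. Hence there are $O(\log X)$ special elements with $\|\sigma\|\ll X$.

\begin{lemma}\label{lem:collisions}
If $\sigma\in\Gamma$ is not special and $\|\sigma\|\ll X$, there are at most $X^{o(1)}$ matrices $M\in\bigcup_d\cA_d$ such that $M\sigma M^{-1}\in\Gamma$.
\end{lemma}

\begin{proof}
Let $M\in\cA_d$ be such a matrix. The lattice $L=dM^{-1}\Z^2$ has index $d$ in $\Z^2$, contains a primitive vector $v$, and is preserved by $\sigma$. So $d$ divides the value at $v$ of the quadratic form $f_\sigma(v)=\det(v,\sigma v)$. Since $Q_M(dM^{-1}z)=dQ(z)$, it also divides $Q_M(v)$. Therefore $d$ divides the resultant of $f_\sigma$ and $Q_M$.

If the resultant were zero, $f_\sigma$ would be a multiple of the irreducible form $Q_M$. Then $\sigma$ would fix both complex isotropic lines of $Q_M$, and would be special. The resultant is thus a non-zero integer of size $X^{O(1)}$, and we conclude by the divisor bound.
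\end{proof}

\subsection{The Farey dissection}

\begin{lemma}\label{lem:farey}
Let $E\geq1$ and $1\leq F\leq T$. There is a set $\mathcal G\subset\Gamma$ of $O(F^2)$ matrices, with entries at most $F$ in absolute value, such that:
\begin{enumerate}
\item the cones $\{\gamma u:u_1>0,\ u_2\geq0\}$, $\gamma\in\mathcal G$, are disjoint, and contain all but $O(T^2/E)$ of the non-zero $v\in\Z^2$ with $|v|\leq T$;
\item $|\gamma u|\geq(u_1+u_2)F/E$ for $\gamma\in\mathcal G$ and $u_1,u_2\geq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Order the primitive vectors with $|g|\leq F$ by argument. Two consecutive ones lie in a common closed octant, and satisfy $\det(g_1,g_2)=1$ and $|g_1|+|g_2|>F$. For $u_1,u_2\geq0$ we have $|u_1g_1+u_2g_2|=u_1|g_1|+u_2|g_2|$, so their cone contains $O(T^2/(|g_1||g_2|))$ of our vectors. Let $\mathcal G$ consist of the pairs with $|g_1|,|g_2|\geq F/E$. The other cones contain $\ll (T^2/F)\sum_{0<|g|<F/E}|g|^{-1}\ll T^2/E$ vectors.
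\end{proof}

\section{Linear and bilinear sums}

Let $m\in\{1,2\}$. For an $m$-tuple $\bN$ of integer matrices, put
$$h_\bN(u)=h(N_1u)\quad(m=1),\qquad h_\bN(u)=h(N_1u)\otimes\overline{h(N_2u)}\quad(m=2).$$
Given $Y\geq1$, we define
$$\cM(\bN)=\sup_{\cD}\Big\|\sum_{u\in\cD\cap\Z^2}h_\bN(u)\Big\|,$$
where $\cD$ runs over the convex subsets of $[0,Y]^2$.

\subsection{The complete average}

\begin{lemma}\label{lem:complete}
Suppose that $Y^{11}\leq B^\delta$. Summing over the tuples of matrices with all entries in $[-B,B]$, we have
$$\sum_\bN\cM(\bN)^2\ll B^{4m}Y^{7/2}.$$
\end{lemma}

\begin{proof}
For integer vectors $u,u'\in[0,2Y]^2$ let $\mathcal R(u,u')=\sum_N\langle h(Nu),h(Nu')\rangle$, the sum being over single matrices in the box. Suppose that $c=|\det(u,u')|\neq0$, so that $c\ll Y^2$. There are $O(Y^2B^2)$ choices for $z'=Nu'$. We have $N=(z,z')(u,u')^{-1}$ with $z=Nu$. For given $z'$, the vector $z$ therefore runs over the points of a convex set with $|z|\ll YB$ which lie in certain classes modulo $c$. By (H2),
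$$\mathcal R(u,u')\ll Y^2B^2\,c^3(YB)^{2-\delta}\ll Y^{10}B^{4-\delta}\leq B^4/Y.$$

Cover $[0,Y]^2$ by $O(Y)$ disjoint squares $S$ of side $Y^{1/2}$. Each contains $O(Y^{3/2})$ linearly dependent pairs of integer vectors, for which we use $\mathcal R\ll B^4$. Hence
$$\sum_\bN\Big\|\sum_{u\in S}h_\bN(u)\Big\|^2\leq\sum_{u,u'\in S}|\mathcal R(u,u')|^m\ll B^{4m}Y^{3/2}.$$
The boundary of a convex set meets $O(Y^{1/2})$ of the squares, so
$$\cM(\bN)\leq\sum_S\Big\|\sum_{u\in S}h_\bN(u)\Big\|+O(Y^{3/2}).$$
The lemma follows by Cauchy's inequality.
\end{proof}

\subsection{The average over the lattices of $Q$}

Let $\cA(D)=\bigcup_{D\leq d<2D}\cA_d$.

\begin{proposition}\label{prop:key}
For each $\vartheta>0$ there is $\eta>0$ with the following property. Suppose that $D\geq X^\vartheta$ and $D^{m+1}\leq X^{1-\vartheta}$. For each $\bM\in\cA(D)^m$, let $\cC_\bM$ be a convex subset of $[-T,T]^2$, where $T\asymp(X/D)^{1/2}$. Then
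$$\sum_{\bM\in\cA(D)^m}\Big\|\sum_{v\in\cC_\bM}h_\bM(v)\Big\|\ll_\vartheta D^{m-1}X^{1-\eta}.$$
\end{proposition}

\begin{proof}
Put
$$Y=X^{\vartheta\delta/22},\qquad E=Y^{1/60},\qquad F=ET/Y,\qquad B=E^3D^{1/2}.$$
Then $Y^{11}\leq B^\delta$, $E^7\leq D^{1/2}$ and $F^2\gg D^m$. We shall bound the sum by $X^{o(1)}D^mT^2/E$, which suffices.

Apply Lemma~\ref{lem:farey}. The vectors outside the cones make an acceptable contribution. For $\gamma\in\mathcal G$, the part of the inner sum belonging to the cone of $\gamma$ is $\sum_{u\in\cD}h_{\bM\gamma}(u)$, where $\bM\gamma=(M_i\gamma)_i$ and $\cD\subset[0,Y]^2$ is convex.

We next pass to cosets. There are $O(D^2)$ cosets $\Gamma N$ of integer matrices with $D\leq\det N<2D$, one for each lattice of rows. Call a coset \emph{round} if it has a representative with entries in $[-B,B]$, and in that case fix one. If a coset is not round, its lattice has a basis vector $w$ with $|w|\ll D/B$. If the coordinates of $w$ have greatest common divisor $g$, then the index is a multiple of $g$, and each index gives at most $g$ lattices. So $w$ accounts for $O(D)$ cosets, and there are $O(D^3/B^2)=O(D^2E^{-6})$ cosets which are not round.

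For an $m$-tuple $\bc$ of cosets, put $\cM(\bc)=\cM(\bN)$ if all of them are round, with representatives $\bN$, and $\cM(\bc)=Y^2$ otherwise. By Lemma~\ref{lem:complete},
\begin{equation}\label{eq:cosets}
\sum_\bc\cM(\bc)^2\ll D^{2m}\big(E^{24}Y^{7/2}+E^{-6}Y^4\big)\ll D^{2m}Y^4E^{-6}.
\end{equation}

Suppose that $M_i\gamma=\sigma N$, where $\sigma\in\Gamma$ and $N$ represents a round coset. Then $\|\sigma\|\ll D^{1/2}F\cdot B/D=E^3F$. For integer $u\in\cD$ we have $|Nu|\geq1$ and $|\sigma Nu|\gg D^{1/2}F/E$. Thus the error in (H1), applied with $z=Nu$, is $O(E^4D^{-1/2})$. Cutting $\cD$ into at most $16$ convex pieces according to the cones in (H1), we obtain
$$\Big\|\sum_{u\in\cD}h_{\bM\gamma}(u)\Big\|\ll\cM(\Gamma\bM\gamma)+Y^2E^4D^{-1/2}.$$
This is trivially true if one of the cosets is not round. Summed over $\gamma$, the second term is $\ll T^2E^6D^{-1/2}\leq T^2/E$, which is acceptable.

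It remains to sum the first term. Let $\nu(\bM,\bc)$ be the number of $\gamma\in\mathcal G$ with $\Gamma\bM\gamma=\bc$. The equality $\Gamma M\gamma=\Gamma M\gamma'$ means that $M\gamma'\gamma^{-1}M^{-1}\in\Gamma$. There are $O(F^2\log X)$ pairs for which $\gamma'\gamma^{-1}$ is special. Applying Lemma~\ref{lem:collisions} to the other pairs, we get
$$\sum_{\bM,\bc}\nu(\bM,\bc)^2\leq X^{o(1)}(F^2D^m+F^4)\leq X^{o(1)}F^4.$$
For given $\bc$, at most $X^{o(1)}$ tuples $\bM$ have the same determinants as $\bc$. By Cauchy's inequality and \eqref{eq:cosets},
$$\sum_{\bM,\bc}\nu(\bM,\bc)\cM(\bc)\leq X^{o(1)}F^2D^mY^2E^{-3}=X^{o(1)}D^mT^2/E.\qedhere$$
\end{proof}

\begin{corollary}\label{cor:types}
For each $\eps\in(0,\frac1{20})$ there is $\eta>0$ such that
\begin{equation}\label{eq:I}
\sum_{d\leq X^{(1-\eps)/2}}\Big\|\sum_{z\in R\cK,\ d\mid Q(z)}h(z)\Big\|\ll_\eps X^{1-\eta}.
\end{equation}
Moreover, if $X^{\eps^2}\leq D\leq X^{1/3-\eps}$, if $I$ is a set of primes in $[D,2D)$, and if $|\beta|\leq1$, then
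\begin{equation}\label{eq:II}
\sum_{p\in I}\ \sum_{z\in R\cK,\ p\mid Q(z)}\beta\big(|Q(z)|/p\big)h(z)\ll_\eps X^{1-\eta}.
\end{equation}
\end{corollary}

\begin{proof}
By (H2), the terms of \eqref{eq:I} with $d\leq X^{\delta/10}$ contribute $O(X^{1-\delta/10})$. For the others, split into dyadic ranges, write $z=Mv$, and use Proposition~\ref{prop:key} with $m=1$.

In \eqref{eq:II}, write $z=Mv$ and fix the form $Q_M\in\cQ$. The coefficient $\beta(|Q_M(v)|)$ then depends only on $v$, which takes $O(X/D)$ values. By Cauchy's inequality, the square of the norm of the sum is
$$\ll\frac XD\sum_{M_1,M_2\in\cA(D)}\Big|\sum_{v:\ M_1v,\,M_2v\in R\cK}\langle h(M_1v),h(M_2v)\rangle\Big|.$$
The inner product is a fixed linear form evaluated at $h_\bM(v)$. Proposition~\ref{prop:key} with $m=2$ bounds this expression by $X^{2-\eta}$.
\end{proof}

\section{Proof of Theorem~\ref{th:general}}\label{sec:sieve}

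The sieve below is that of~\cite{DFI}, simplified by the power savings in Corollary~\ref{cor:types}. We use the standard upper bound
\begin{equation}\label{eq:upper}
\#\{0<|v|\leq T:\ P^-(|Q'(v)|)\geq T^{1/10}\}\ll T^2/\log T\qquad(Q'\in\cQ).
\end{equation}
Fix $\eps\in(0,\frac1{20})$, and put $y_1=X^{\eps^2}$ and $y_2=X^{1/3-\eps}$. For $1\leq n<X$ let
$$W(n)=1-\#\{p\mid n:\ X^{1/3}\leq p\leq X^{1/2-\eps}\},$$
so that $|W(n)|\leq1$.

The indicator function of the primes equals $W(n)\mathbf 1_{P^-(n)\geq y_2}$, except possibly in two cases:
\begin{itemize}
\item $n\leq X^{1-2\eps}$;
\item $P^-(n)\geq y_2$, and $n$ has a prime factor in $J=[y_2,X^{1/3})\cup(X^{1/2-\eps},X^{1/2}]$.
\end{itemize}
Indeed, outside these cases a composite $n$ with $P^-(n)\geq y_2$ is a product of two primes, exactly one of which is counted in $W(n)$. Now take $n=|Q(z)|$ with $z$ primitive and $|z|\leq R$. Each $n$ has at most $X^{o(1)}$ representations, so the first case occurs $O_\eps(X^{1-\eps})$ times. By Lemma~\ref{lem:lattices} and \eqref{eq:upper}, the second occurs $\ll\sum_{p\in J}X/(p\log X)\ll\eps X/\log X$ times when $X$ is large.

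Next we have
\begin{equation}\label{eq:buchstab}
W(n)\mathbf 1_{P^-(n)\geq y_2}=W(n)\mathbf 1_{P^-(n)\geq y_1}-\sum_{\substack{y_1\leq p<y_2\\ p\mid n}}W(n/p)\mathbf 1_{P^-(n/p)\geq p}.
\end{equation}

For the first term we use the fundamental lemma \cite[Lemma~6.3]{IK}. Let $g(d)$ be the proportion of $z$ modulo $d$ with $d\mid Q(z)$. We have $g(p)<1$, $g(p)\leq2/p$ and $\prod_{p<y}(1-g(p))\ll1/\log y$. The lemma provides weights $|\lambda_d^\pm|\leq1$, supported on squarefree $d\leq X^{\eps/2}$ composed of primes less than $y_1$, such that
$$\sum_{d\mid n}\lambda_d^-\leq\mathbf 1_{P^-(n)\geq y_1}\leq\sum_{d\mid n}\lambda_d^+,\qquad\sum_d(\lambda_d^+-\lambda_d^-)g(d)\ll\frac{\exp(-1/(2\eps))}{\log y_1}.$$
The number of $0<|z|\leq R$ with $d\mid Q(z)$ is $4R^2g(d)+O(d^2R)$. We may therefore replace $\mathbf 1_{P^-(n)\geq y_1}$ by $\sum_{d\mid n}\lambda_d^+$, at a total cost $\ll\eps^{-2}\exp(-1/(2\eps))X/\log X\ll\eps X/\log X$. After expanding $W(n)$, what remains is bounded by \eqref{eq:I}.

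For the second term of \eqref{eq:buchstab}, let $\Delta=(\log X)^{-3}$ and split the range of $p$ into $O((\log X)^4)$ intervals $[D,(1+\Delta)D)$. Replace the condition $P^-(n/p)\geq p$ by $P^-(n/p)\geq D$. This matters only when $n$ has a second prime factor $p'<p$ in the same interval. By Lemma~\ref{lem:lattices}, the error is $\ll X\sum_{p,p'}1/(pp')\ll_\eps\Delta X$. Each interval is now covered by \eqref{eq:II}.

We have shown that $\sum_{z\in\Omega_R}h(z)\ll\eps X/\log X$ for $X$ large in terms of $\eps$, with a constant independent of $\eps$ and $\cK$. This proves the theorem.\qed

\section{Multiplier systems}\label{sec:mult}

Let $h$ be given by \eqref{eq:h}, with $\rho$ and $\kappa$ as in Theorem~\ref{th:main}. We regard $\theta$, $r$ and $\tau$ as functions on $\tG$. If the image of $g$ has columns $g_1,g_2$, then $r$ is the Euclidean length of $g_1$ and $\tau=\langle g_1,g_2\rangle/r^2$. The expression $\e(-\kappa\tau(\gamma))\rho(\gamma)\xi$ is unchanged when $\gamma$ is replaced by $\gamma n(1)$.

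\subsection{Modularity}

Lift $\sigma$ to $\tGa$. Then $\sigma\gamma_z\in k(2\pi j)\gamma_{\sigma z}n(\Z)$ for an integer $j$. The map $\theta\mapsto\theta(\sigma k(\theta))$ is increasing and commutes with translation by $2\pi$. As a function of the argument of $z$ in $(-\pi,\pi]$, the integer $j$ is therefore constant on each of at most two half-open intervals. Halving them gives at most four convex cones.

Since $n(\tau)a(r)=a(r)n(\tau/r^2)$, we have
$$\tau(\sigma\gamma_z)-\tau_z=\frac{\tau(\sigma k(\theta))}{r^2}\ll\frac{\|\sigma\|}{|z|\,|\sigma z|},$$
where $\theta$ and $r$ are the coordinates of $\gamma_z$. Thus (H1) holds with $U=\rho(k(-2\pi j)\sigma)$.

\subsection{A uniform spectral gap}

Let $\Gamma_c$ be the preimage of $\Gamma(c)$ in $\tGa$. In proving (H2) we may replace $c$ by a bounded multiple. So we assume that $c\geq3$, and that $\rho$ is trivial on $\Gamma_c$ if it is congruence. Let $\Pi_c$ be the representation of $\tG$, by right translation, on the functions $f:\tG\to\cV$ which satisfy $f(\gamma g)=\rho(\gamma)f(g)$ for $\gamma\in\Gamma_c$ and are square-integrable on $\Gamma_c\backslash\tG$. Let $\Pi_c^0$ be the orthogonal complement of the constants if $\rho$ is congruence, and $\Pi_c^0=\Pi_c$ otherwise.

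Let $\mathsf H,\mathsf N_+,\mathsf N_-$ be the standard basis of $\mathfrak{sl}_2$, and let $\mathsf C=\mathsf H^2+2\mathsf H+4\mathsf N_-\mathsf N_+$ be the Casimir element.

\begin{lemma}\label{lem:gap}
There is $\lambda\in(0,1)$, independent of $c$, such that the spectrum of $\mathsf C$ on $\Pi_c^0$ avoids $(-\lambda,0)$. Moreover $\Pi_c^0$ has no non-zero invariant vector, and $0$ lies in the spectrum only if $\rho$ factors through $\Gamma$.
\end{lemma}

\begin{proof}
The central element $k(2\pi)$ acts by a scalar $\e(\alpha)$. Consider an irreducible constituent, on which $\mathsf C$ acts by a real number $\omega$. Its weights under $k(\theta)$ lie in $\alpha+\Z$. On a unit vector of weight $w$, the operators leading to the weights $w\pm2$ have squared norm $w^2\pm2w-\omega$. Choose a weight with $|w|$ minimal. If $|w|\leq1$, then $\omega\leq w^2-2|w|\leq-|w|$. If $|w|>1$, then $\omega=|w|(|w|-2)$. In both cases $|\omega|$ is at least the distance from $\alpha$ to $\Z$, which settles the case $\alpha\notin\Z$.

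Suppose that $\alpha\in\Z$, so that $\rho$ factors through $\Gamma$. The same inequalities show that only constituents with a vector of weight $0$ need attention. On such vectors $-\mathsf C/4$ is the hyperbolic Laplacian, and we must bound its spectrum away from zero. If $\rho$ is congruence, this is Selberg's theorem~\cite{Selberg}.

Let $\rho$ be noncongruence, and suppose that the bottom of the spectrum is less than a small number $\mu^2$. Let $L$ be the regular representation of $\Gamma/\Gamma(c)$. By induction from $\Gamma(c)$ to $\Gamma$, we get a $\Gamma$-equivariant function $f$ from the upper half-plane to $\cV\otimes L$ with $\int\|f\|^2=1$ and $\int\|\nabla f\|^2\leq\mu^2$ on the standard fundamental domain. Hardy's inequality $\int\|\varphi\|^2y^{-2}dy\leq4\int\|\varphi'\|^2dy$, applied in the cusp after a smooth cut-off, shows that a fixed compact part of the domain carries mass $\gg1$. Apply Poincar\'e's inequality on a disc containing this part and its images under two generators of $\Gamma$. The mean of $f$ on the disc, once normalized, is a unit vector in $\cV\otimes L$ which the generators move by $O(\mu)$.

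View this vector as a map $A:\cV^*\to L$. Then $A^*A$ commutes with the generators up to $O(\mu)$, and so is within $O(\mu)$ of a scalar, because $\rho$ is irreducible. After rescaling and perturbing, we may assume that $A$ is an isometry. The projection $AA^*$ is moved by $O(\mu)$ in the Hilbert--Schmidt norm of ${\rm End}(L)$, a representation of $\Gamma/\Gamma(c)$. By Selberg's theorem in the form of property $(\tau)$ \cite{Lubotzky}, it is within $O(\mu)$ of an invariant self-adjoint operator. The spectral projection of this operator for $(\frac12,\infty)$ is invariant, has rank $\dim\cV$, and is within $O(\mu)$ of $AA^*$. Hence, on the generators, $\rho^*$ is within $O(\mu)$ of a unitary congruence representation of the same dimension.

There are only finitely many of those up to equivalence. This follows from Jordan's theorem, since $SL(2,\widehat\Z)$ has finitely many open subgroups of each index, all with finite abelianization. Their equivalence classes are compact and do not contain $\rho^*$. So $\mu$ is bounded below independently of $c$.
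\end{proof}

Let $\mathcal S(f)=\|f\|+\|\mathsf Hf\|+\|\mathsf N_+f\|+\|\mathsf N_-f\|$. The next lemma is proved by Ratner's method~\cite{Ratner}, which we repeat because the weight is real.

\begin{lemma}\label{lem:mixing}
For smooth vectors $f_1,f_2$ of $\Pi_c^0$ and $r\geq1$, we have, uniformly in $c$,
$$\langle\Pi_c(a(r))f_1,f_2\rangle\ll r^{-\lambda/4}\mathcal S(f_1)\mathcal S(f_2).$$
\end{lemma}

\begin{proof}
By direct integral decomposition and Cauchy's inequality, it suffices to treat a non-trivial irreducible representation on which $\mathsf C=\omega=\nu^2-1$, with $\omega\notin(-\lambda,0)$ and ${\rm Re}\,\nu\geq0$. Normalize $\mathcal S(f_i)=1$, and let $\phi(t)$ be the matrix coefficient at $r=\exp t$. Then $\phi$ and $\phi'$ are bounded by $1$. Moving $\mathsf N_-$ past $a(r)$ in the definition of $\mathsf C$ gives
$$\phi''+2\phi'-\omega\phi=O(\exp(-2t)).$$
If $\omega\leq-\lambda$, then ${\rm Re}\,\nu\leq1-\lambda/2$, and variation of constants gives $\phi(t)\ll(1+t)\exp(-\lambda t/2)$.

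If $\omega\geq0$, then $\nu\geq1$. The function $\psi=\phi'+(1+\nu)\phi$ satisfies $\psi'+(1-\nu)\psi\ll\exp(-2t)$. Also $\exp((1-\nu)t)\psi(t)\to0$. This is clear for $\nu>1$. For $\nu=1$ it follows from the Howe--Moore theorem~\cite{HM}, since the representation then factors through $SL(2,\R)$. Integrating from infinity gives $\psi(t)\ll\exp(-2t)$, and a second integration gives $\phi(t)\ll(1+t)\exp(-2t)$.
\end{proof}

\subsection{Cancellation in progressions}

We now use the smoothing argument of~\cite{DRS}. Choose $\chi\in C_c^\infty(-1,1)$ with $\sum_{j\in\Z}\chi(\tau+j)=1$. For $g\in\tG$ with first column $g_1$, put
$$\Psi(g)=\mathbf 1_\cC(g_1)\,\mathbf 1_{-\pi<\theta\leq\pi}\,\mathbf 1_{r\geq1/2}\,\chi(\tau)\e(-\kappa\tau).$$
The sum in (H2) equals $\sum_{\gamma\in\mathcal Z}\Psi(\gamma)\rho(\gamma)\xi$, where $\mathcal Z$ is the set of $\gamma\in\tGa$ with first column congruent to $z_0$ modulo $c$. If this set is not empty, it is a union of cosets $\Gamma_c\gamma_0n(j)$, $0\leq j<c$.

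Let $\varphi\geq0$ be a standard smooth bump function of integral $1$, supported within a small distance $\epsilon$ of the identity. For a unit vector $\xi'\in\cV$, set
$$f_1(g)=\sum_{\gamma\in\mathcal Z}\varphi(\gamma^{-1}g)\rho(\gamma)\xi,\qquad f_2(g)=\sum_{\gamma\in\Gamma_c}\varphi(\gamma^{-1}g)\rho(\gamma)\xi'.$$
Then $\mathcal S(f_1)\mathcal S(f_2)\ll c^{1/2}\epsilon^{-5}$, and unfolding gives
\begin{equation}\label{eq:unfold}
\int_{\tG}\Psi(g)\langle\Pi_c(g)f_1,f_2\rangle\,dg=\sum_{\gamma\in\mathcal Z}\langle\rho(\gamma)\xi,\xi'\rangle\iint\varphi(g')\varphi(g'')\Psi(g'^{-1}\gamma g'')\,dg'dg''.
\end{equation}

Near the support of $\Psi$, multiplication on either side by an element of the support of $\varphi$ changes $\theta$, $\log r$ and $\tau$ by $O(\epsilon)$. Each first column arises from $O(1)$ relevant elements $\gamma$. There are $O(\epsilon T^2+T)$ integer points within $O(\epsilon T)$ of the boundary of $\cC$ or of the negative horizontal axis. So the right-hand side of \eqref{eq:unfold} is the inner product of our sum with $\xi'$, up to $O(\epsilon T^2+T)$.

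On the left-hand side the Haar measure is $r\,dr\,d\theta\,d\tau$. If $\rho$ is congruence, the constants contribute nothing. Indeed, for $\kappa\notin\Z$ the projection of $f_1$ on them is proportional to $\sum_{0\leq j<c}\e(j\kappa)=0$, and for $\kappa\in\Z\smallsetminus\{0\}$ we have $\int\Psi=0$. Since $k(\theta)$ and $n(\tau)$, $|\tau|\leq1$, change $\mathcal S$ by a bounded factor, Lemma~\ref{lem:mixing} bounds the left-hand side by $O(c^{1/2}\epsilon^{-5}T^{2-\lambda/4})$. Taking $\epsilon\asymp T^{-\lambda/24}$ proves (H2) with $\delta=\lambda/24$. Theorem~\ref{th:main} now follows from Theorem~\ref{th:general}.

\section{Proofs of the applications}

\subsection{Noncongruence subgroups}

\begin{proof}[Proof of Corollary~\ref{cor:orbit}]
Let $\phi(\gamma)$ be $1$ if the first column of $\gamma\in\Gamma$ lies in $\Lambda z_0$, and $0$ otherwise. This defines an element of $L^2(\Lambda\backslash\Gamma)$ fixed by right translation by $n(1)$. Its projection $\overline\phi$ on $L^2(\overline\Lambda\backslash\Gamma)$ is the analogous function for $\overline\Lambda z_0$, multiplied by $[\overline\Lambda_0:\Lambda_0]/[\overline\Lambda:\Lambda]$. Any vector of $L^2(\Lambda\backslash\Gamma)$ fixed by some $\Gamma(c)$ lies in $L^2(\overline\Lambda\backslash\Gamma)$. So the orthogonal complement of this subspace has no congruence constituent. Apply Theorem~\ref{th:main} with $\kappa=0$ to the irreducible components of $\phi-\overline\phi$, and evaluate at the identity.
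\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:compact}]
The trivial representation, with $\kappa\in\Z\smallsetminus\{0\}$, shows that $\tau_z$ is equidistributed. A non-trivial irreducible representation of $K$ gives an irreducible $\rho$ with infinite image. For an eigenvector $\xi$ of $\rho(n(1))$, we may change $\kappa$ by any integer. Hence $\E_R\big(\psi(\tau_z)h(z)\big)\to0$ for every trigonometric polynomial $\psi$. By approximation in $L^1$ and the equidistribution of $\tau_z$, this extends to $\psi(\tau)=\e((j+\kappa)\tau)$ with $j\in\Z$. Weyl's criterion concludes the proof.
\end{proof}

\subsection{Modular symbols}

\begin{proof}[Proof of Corollary~\ref{cor:symbols}]
The function $\phi(\gamma)=\e(t\langle\gamma\infty\rangle)$ on $\Gamma$ restricts to a non-trivial character $\chi$ of $\Gamma_1(N)$. It is a vector of the representation induced from $\chi$, and is fixed by $n(1)$. If this representation had a congruence constituent, $\ker\chi$ would be a congruence subgroup. Now $\chi$ is trivial on parabolic elements, and in particular on all conjugates of $n(N)$. By Wohlfahrt's theorem~\cite{Wohlfahrt}, a congruence subgroup containing these conjugates contains $\Gamma(N)$. As $\chi(n(1))=1$, the character would be trivial. So Theorem~\ref{th:main} applies to every component of $\phi$.
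\end{proof}

\subsection{Dedekind sums}

We recall three facts from~\cite{RG}. For $\gamma=\smat{a&\beta\\ b&d}\in\Gamma$ with $b>0$, the number $\Phi(\gamma)=(a+d)/b-12s(a,b)$ is an integer, and the Dedekind eta function satisfies
\begin{equation}\label{eq:eta}
\log\eta(\gamma w)=\log\eta(w)+\tfrac12\log(-i(bw+d))+\tfrac{\pi i}{12}\Phi(\gamma).
\end{equation}
If $a>0$, the reciprocity formula reads
\begin{equation}\label{eq:recip}
a\Phi(\gamma)=12a\,s(b,a)+\beta-b+3a.
\end{equation}
Finally,
\begin{equation}\label{eq:cong}
12b\,s(a,b)\equiv0\md3\quad(3\nmid b),\qquad 12b\,s(a,b)\equiv b+1-2\jac ab\md8\quad(2\nmid b).
\end{equation}

\begin{proof}[Proof of Corollary~\ref{cor:dedekind}]
An element of $\tGa$ is a matrix together with a branch $\ell(w)$ of $\log(bw+d)$. The formula $\frac{\pi i}{12}\Theta=\log\eta(\gamma w)-\log\eta(w)-\frac12\ell(w)$ defines a homomorphism $\Theta:\tGa\to\Z$ with $\Theta(n(1))=1$. For $y>0$ we have $\Theta(\gamma_z)=\Phi(\gamma_z)-3$. Also $\tau_z=d/y-x/(y(x^2+y^2))$, where $d$ is the lower right entry of $\gamma_z$. Take $\rho=\e(-t\Theta/12)$ and $\kappa=-t/12\ne0$. Then
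$$h(z)=\e\Big(ts(x,y)+\frac t4-\frac{tx}{12y}\Big(1+\frac1{x^2+y^2}\Big)\Big).$$
Discard the points with $y<\eps R$. By the upper bound sieve there are $O(\eps R^2/\log R)$ of them when $R$ is large. Cut the rest into $O_\eps(1)$ sectors on which $x/y$ varies by at most $\eps$, and apply Theorem~\ref{th:main} to each. Letting $\eps\to0$ gives $\E_R\,\e(ts(x,y))\to0$ for all $t\neq0$, as required.
\end{proof}

We turn to Theorem~\ref{th:values}. Let $\cX$ be the set of $\gamma=\smat{a&\beta\\ b&d}\in\Gamma$ with $b>0$ and $(a+d)/b=k/q$. Replacing $\gamma$ by $\gamma n(1)$ increases $\Phi$ by $1$ and does not change $(a,b)$. So $k/q$ is a value of $12s$ if and only if $0\in\Phi(\cX)$.

\begin{lemma}\label{lem:period}
The set $\Phi(\cX)$ is a union of residue classes modulo $24$.
\end{lemma}

\begin{proof}
Let $\upsilon=n(k/q)\in SL(2,\Q)$ and $H=\Gamma\cap\upsilon^{-1}\Gamma\upsilon\supset\Gamma(q^2)$. Put $G(w)=\log\eta(w+k/q)-\log\eta(w)$. Since $\exp(24G)$ is $H$-invariant, there is a homomorphism $\psi:H\to\Z$ with $G(\sigma w)=G(w)+\frac{\pi i}{12}\psi(\sigma)$.

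A matrix $\gamma\in\Gamma$ lies in $\cX$ exactly when $\upsilon^{-1}\gamma$ has trace $0$ and a positive lower left entry. The fixed point of $\upsilon^{-1}\gamma$ is then $w_\gamma=(i-d)/b$, and \eqref{eq:eta} gives $G(w_\gamma)=\frac{\pi i}{12}\Phi(\gamma)$. For $\sigma\in H$, the matrix $\gamma'=\upsilon\sigma\upsilon^{-1}\gamma\sigma^{-1}$ lies in $\cX$, and $w_{\gamma'}=\sigma w_\gamma$. Hence $\Phi(\gamma')=\Phi(\gamma)+\psi(\sigma)$, and it suffices to show that $24\in\psi(H)$.

Suppose not. Then there is a prime $p$, with $p^j\,\|\,24$ and $j\geq0$, such that $\psi(H)\subset p^{j+1}\Z$. With $l=24/p^j$, the function $\exp(lG/p)$ is a modular function for the congruence subgroup $H$, holomorphic away from the cusps. Up to a constant, its expansion in $x=\e(w)$ is $A(x)^{l/p}$, where
$$A(x)=\prod_{n\geq1}\frac{1-\zeta^nx^n}{1-x^n},\qquad\zeta=\e(k/q).$$
The coefficients lie in $\Q(\zeta)$, and they have bounded denominators because $H$ is congruence \cite[Theorem~3.52]{Shimura}. The $p$-th power of the series is integral, so the series is integral by Gauss's lemma. The coefficient of $x$ then shows that $(1-\zeta)/p$ is an algebraic integer. It is non-zero, and its conjugates have modulus at most $2/p$. So $p=2$ and $\zeta=-1$. But then $A^{3/2}=1+3x+\frac92x^2+\cdots$, a contradiction.
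\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:values}]
The elements of $\cX$ are given by $b=qn$ and $d=kn-a$, where $n\geq1$ and
$$a^2+1=nt,\qquad t=ka-q\beta.$$
By Lemma~\ref{lem:period}, we must decide whether one of them, which we may take with $a>0$, has $24\mid\Phi$. We shall use \eqref{eq:recip}, \eqref{eq:cong} and the identity $b\Phi=kn-12b\,s(a,b)$.

Note that $3\nmid n$. If $3\nmid q$, then $3\mid\Phi$ if and only if $3\mid k$. If $3\mid q$, then $3\nmid a$, and $3\mid\Phi$ if and only if $3\mid\beta$.

An odd positive divisor $l$ of $a^2+1$ satisfies $l\equiv1\md4$. It also satisfies $\jac al=\jac2l$, since $(a+1)^2\equiv2a\md l$. If $b$ is odd, we treat the cases $n\equiv1,5\md8$ in turn and find
\begin{equation}\label{eq:odd}
8\mid\Phi\iff k\equiv q+1-2\jac aq\md8.
\end{equation}
If $a$ and $t$ are odd, then $n\equiv2\md8$ and $\jac na=\jac ta=\jac2t$. In this case \eqref{eq:recip} gives
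\begin{equation}\label{eq:even}
8\mid\Phi\iff\beta\equiv2q+3+2\jac qa\jac2t\md8.
\end{equation}

Suppose that $24\mid\Phi$. We have seen that (i) holds. Let $q$ be odd. If $n$ is odd, (ii) and (iii) follow from \eqref{eq:odd}. If $n$ is even, then $a$ and $t$ are odd, $t\equiv3-2\jac2t\md 8$, and \eqref{eq:even} gives
$$ka=t+q\beta\equiv5+3q+2\jac2t\big(q\jac qa-1\big)\md8.$$
This again implies (ii) and (iii).

Conversely, assume (i)--(iii). We choose $a_0>0$ prime to $q$ and an integer $\beta_0$, and put $t_0=ka_0-q\beta_0$. Modulo $3$, take $\beta_0\equiv0$ if $3\mid q$, and $\beta_0\equiv1$ otherwise. The remaining choices are as follows.
\begin{itemize}
\item If $q$ is odd, take $a_0$ even and satisfying the congruence in \eqref{eq:odd}. This is possible by (ii) and (iii). Then choose $\beta_0$ modulo $8$ so that $t_0\equiv1\md8$.
\item If $q$ is even, take $ka_0\equiv q+1\md8$ and $\beta_0\equiv2q+3+2\jac q{a_0}\md8$. Then $\beta_0\equiv1\md4$, so that again $t_0\equiv1\md8$.
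\end{itemize}
In both cases $t_0$ is prime to $24q$. By Dirichlet's theorem there is a prime $t\equiv t_0\md{24q}$. Choose $a>0$ with $a\equiv a_0\md{24q}$ and $a^2\equiv-1\md t$. Then $\beta=(ka-t)/q\equiv\beta_0\md{24}$, and $n=(a^2+1)/t$ defines an element of $\cX$. By the criteria above it has $24\mid\Phi$.
\end{proof}

\end{document}
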